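\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=9in,width=6.5in,centering]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\dfn}[1]{\textbf{\emph{#1}}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotics of Smale's Mean Value Constant]
{Geometry of Critical Points and the Asymptotics of Smale's Mean Value Constant}
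\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Smale's mean value problem, critical values, path-lifting, length--area method}
\subjclass{Primary 30C10; Secondary 30C55, 30C85, 65H05}

\begin{abstract}
Let $K_d$ be the least constant such that every polynomial $f$ of degree $d$ with $f(0)=0$ and $f'(0)=1$ has a critical point $c$ with $|f(c)|\le K_d|c|$. In his analysis of root-finding, Smale proved that $K_d\le4$ and conjectured that $K_d=1-1/d$. The conjecture was recently disproved, and it is now known that $\sup K_d=4$. We determine how the constant depends on the degree:
\[
K_d=4-\bigl(4\pi+o(1)\bigr)\sqrt{\frac{\log\log\log d}{\log d}}\qquad(d\to\infty).
\]
The upper bound comes from lifting paths through the logarithm of the derivative and measuring the area they occupy. The lower bound comes from an explicit conformal map onto a comb.
\end{abstract}

\maketitle
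\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the best constant in Smale's mean value inequality. For a polynomial $f$ of degree $d\ge2$ with $f(0)=0$ and $f'(0)\ne0$, put
\[
S(f)=\min_{f'(c)=0}\left|\frac{f(c)}{c\,f'(0)}\right|,
\qquad K_d=\sup_{\deg f=d}S(f).
\]
By translation, $K_d$ is the least number such that, for every $f$ of degree $d$ and every regular point $z$, some critical point $c$ satisfies $|f(z)-f(c)|\le K_d\,|f'(z)|\,|z-c|$. We obtain an asymptotic formula for $4-K_d$.

\subsection*{Background}
A path-lifting method finds a root of $f$ by continuing a branch of $f^{-1}$ along a segment. The length of a step is limited by the critical values, so one needs to compare their position with data available at the current point. Smale \cite{Sm81} made this comparison with the theory of univalent functions. The same estimates govern the step size in the analysis of Kim, Martens and Sutherland \cite[\S6]{KMS}.

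One of them is $K_d\le4$, a consequence of Koebe's one-quarter theorem. Smale asked for the true constant and suggested $1$, or even $1-1/d$. He later appended the question to his problems for this century \cite{Sm00}.

Smale's proof uses a single critical value. A theme of \cite{KMS} is that one should follow a whole family of lifted rays and account for all the critical values that affect them. We apply this idea to the logarithm of the derivative.

\subsection*{Main Results}
Throughout, we write
\[
\sigma_d=\sqrt{\frac{\log\log\log d}{\log d}} .
\]
The first result is an inequality for all polynomials of large degree.

\begin{thmA}
Let $0<k<\pi$. If $d$ is sufficiently large, then every polynomial $f$ of degree $d$ with $f(0)=0$ and $f'(0)\neq0$ satisfies $S(f)<4e^{-k\sigma_d}$.
\end{thmA}

The second shows that $\pi$ cannot be replaced by a larger number.

\begin{thmB}
Let $k>\pi$. For every sufficiently large $d$ there is a polynomial $f$ of degree $d$ with $S(f)>4e^{-k\sigma_d}$.
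\end{thmB}

Together they give the asymptotic solution of Smale's problem.

\begin{thmC}
As $d\to\infty$,
\[
K_d=4-\bigl(4\pi+o(1)\bigr)\sqrt{\frac{\log\log\log d}{\log d}} .
\]
\end{thmC}

\begin{rem}
Let $d(\eps)$ be the least degree of a polynomial with $S(f)>4-\eps$. Inverting the formula gives
\[
\log d(\eps)\sim16\pi^2\,\eps^{-2}\log\log(1/\eps)\qquad(\eps\to0).
\]
\end{rem}

Here is an informal account of the formula. Suppose that $S(f)=4e^{-\eps}$. The branch of $f^{-1}$ at $0$ is then close to a Koebe function. In a suitable flat metric, its image misses only a thin neighborhood of a slit, of area at most $2\pi\eps$. All the small critical values come from critical points near the tip of the slit.

These critical points are joined to the rest of the slit by narrow \dfn{valleys}, in which $|f'|$ is very small. The valleys are separated by \dfn{ridges}, in which $|f'|$ is very large. A valley or ridge of length $\theta$ needs area $\pi\theta^2/\log d$, so there cannot be too many. On the other hand, if there are only $n$ of them, then $\log|f'|$ needs a layer of thickness about $n^{-1}\log\log(1/\eps)$ to rise to the height of the ridges. Balancing the two costs along the slit gives $\eps=\pi\sigma_d$.

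\subsection*{Related Work}
The equality $K_d=1-1/d$ holds for $d\le4$; see Tischler \cite{Ti}. Beardon, Minda and Ng \cite{BMN}, Conte, Fujikawa and Lakic \cite{CFL}, and Fujikawa and Sugawa \cite{FS} improved Smale's bound by amounts of order $1/d$. The strongest earlier upper bound for large $d$ that we know of is Crane's \cite{Cr}: $K_d<4-2.263/\sqrt d$ for $d\ge8$.

In 2026 the AI system GPT-6 Astra produced a formally verified proof that $S(f)>1$ for some polynomial of large, unspecified degree. For this and subsequent work, see Adamczewski and Colbrook \cite{AC} and Jatar and Ng \cite{JN1,JN2}. The closest result to ours is that of Goel \cite{Go}, who proved that $\sup_dK_d=4$. We are not aware of an earlier determination of even the order of magnitude of $4-K_d$.

Our lower bound follows the general plan of this recent work. One first constructs a holomorphic function on a Jordan domain, as a function on the disk together with a univalent map \cite{Go,JN2}. One then adds a high power which keeps the remaining critical points near the boundary, as in \cite[Proposition~2.1]{Go}. Related approximation theorems are due to MacLane \cite{Ma} and to Bishop and Lazebnik \cite{BL}. What we add is a function and a domain which are asymptotically optimal, and a form of the last step which loses almost nothing in the degree. The upper bound uses three classical tools: the area theorem, the length--area method, and Carleman's differential inequality \cite{Ca}. Neither proof relies on the recent papers.

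\subsection*{Organization}
Section~\ref{prelim} introduces the flat metric and two general lemmas. Section~\ref{branch} describes a nearly extremal polynomial, Section~\ref{lifts} estimates the area of its valleys and ridges, and Section~\ref{upper} proves Theorem~1. Section~\ref{glue} converts a holomorphic function into a polynomial of controlled degree. The function and its domain are built in Sections~\ref{model} and~\ref{comb}. Section~\ref{lower} proves Theorems~2 and~3, and Section~\ref{remarks} contains remarks and a question.

\section{Preliminaries}\label{prelim}

We write $D_r(z)$ for an open disk and $\HH$ for the upper half-plane. The notation $A\lesssim B$ means $A=O(B)$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Each of the two proofs has a small fixed parameter $\eta\in(0,1/10)$ and a large parameter tending to infinity. Implied constants and $o(\cdot)$ terms may depend on $\eta$ and $k$, and are otherwise uniform.

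We use the standard distortion theorems for univalent functions \cite{Du}. In particular, if $\varphi$ is univalent on $D_\rho(0)$ with $\varphi(0)=0$ and $\varphi'(0)=1$, then
\begin{equation}\label{koebe}
|\varphi(w)|\ge\frac{|w|}{(1+|w|/\rho)^2},\qquad \varphi(D_\rho(0))\supset D_{\rho/4}(0).
\end{equation}

For $\zeta=x+iy$, let
\[
J(\zeta)=-\frac1{4\cos^2(\zeta/2)} .
\]
This is the Koebe function $w/(1-w)^2$ at $w=-e^{i\zeta}$. As a map of the sphere, the Koebe function is a double cover branched over $-1/4$ and $\infty$. So $J$ identifies $\widehat\C\smallsetminus\{0\}$ with the quotient of $\C$ by the maps $\zeta\mapsto\pm\zeta+2\pi m$, $m\in\mathbb Z$. The Euclidean metric descends to the \dfn{flat metric}, and all areas in the $z$-sphere are measured in it. Both $|y|$ and
\[
\theta=\operatorname{dist}(x,2\pi\mathbb Z)\in[0,\pi]
\]
are functions of $z=J(\zeta)$. We have
\begin{equation}\label{J}
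|z|^{-1}=4\cos^2(\theta/2)+4\sinh^2(y/2),\qquad J'(\zeta)^2=-z^2(1+4z).
\end{equation}

Let $h$ be holomorphic and nonconstant near the closure of a bounded open set $G$. If an arc $\Gamma$ contains no critical value of $h$, then each component of $G\cap h^{-1}(\Gamma)$ is an arc mapped injectively into $\Gamma$. We call these components the \dfn{lifts} of $\Gamma$, and write $\Sq(\Gamma)$ for the sum of the squares of their lengths. Let $C_R$ be the arc $\{Re^{i\alpha}:0\le\alpha<2\pi\}$.

\begin{lem}[Length--area]\label{LA}
For $0<R_1<R_2$ and a measurable set $I$ of angles,
\begin{align*}
\int_I\Sq\bigl([R_1,R_2]e^{i\alpha}\bigr)\,d\alpha
&\le\log\frac{R_2}{R_1}\cdot\area\{\zeta\in G:R_1\le|h|\le R_2,\ \arg h\in I\},\\
\int_{R_1}^{R_2}\Sq(C_R)\,\frac{dR}R&\le2\pi\area\{\zeta\in G:R_1\le|h|\le R_2\}.
\end{align*}
\end{lem}

\begin{proof}
Parametrize each lift by $\log|h|$ or by $\arg h$. Its speed is $|h/h'|$. Apply the Cauchy--Schwarz inequality on each lift, sum, and integrate. The Jacobian of $\zeta$ with respect to $\log h$ is $|h/h'|^2$.
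\end{proof}

\begin{lem}[Carleman's method]\label{carleman}
Let $u$ be subharmonic and locally Lipschitz in the strip $\eta<x<2\pi-\eta$. Suppose that $0\le u\le N$, that $u(2\pi-\zeta)=u(\zeta)$, and that $u=0$ for $|y|\ge1$. If $u\ge1$ at a point with real part $x_0\in(5\eta,\pi]$, then the area $A$ of $\{u>0,\ x\le\pi\}$ satisfies
\[
A\ge\frac{\pi(x_0-4\eta)^2}{\log N+O(1)} .
\]
\end{lem}

\begin{proof}
Let $I(x)=\int u^2\,dy$, and let $w(x)\le2$ be the length of $\{u>0\}$ on the vertical line at $x$. Since $\Delta(u^2)\ge2|\nabla u|^2$, the function $I$ is convex. Where $I>0$, the inequalities of Cauchy--Schwarz and Wirtinger give
\[
I''\ge2\int(u_x^2+u_y^2)\,dy\ge\frac{(I')^2}{2I}+\frac{2\pi^2}{w^2}I\ge\max\Bigl(I,\frac{2\pi}w|I'|\Bigr)
\]
in the sense of distributions. By symmetry, $I$ is nonincreasing on $(\eta,\pi]$. The sub-mean value inequality on a disk of radius $\eta$ therefore gives $I(x_0-\eta)\ge\eta$. Hence $|I'(x_0-2\eta)|\ge\eta^2$, and
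\[
|I'(2\eta)|\ge\eta^2\exp\Bigl(2\pi\int_{2\eta}^{x_0-2\eta}\frac{dx}{w}\Bigr)\ge\eta^2\exp\frac{2\pi(x_0-4\eta)^2}A .
\]
Finally, $\eta|I'(2\eta)|\le\sup I\le2N^2$.
\end{proof}

\section{The Inverse Branch of a Nearly Extremal Polynomial}\label{branch}

In Sections~\ref{branch}--\ref{upper}, $k>0$ is fixed and $f$ is a polynomial of large degree $d$ with
\[
S(f)\ge K:=4e^{-\eps},\qquad\eps=k\sigma_d .
\]
Put $\ell=\log\log\log d$. Then
\begin{equation}\label{params}
\eps^2\log d=k^2\ell,\qquad\log\log(1/\eps)=\ell+O(1).
\end{equation}
After scaling the source and the target, we may assume that $f'(0)=1$ and that a critical value of least modulus $\rho$ is taken at the critical point $-1/4$. Thus $\rho\ge e^{-\eps}$.

Let $\varphi$ be the branch of $f^{-1}$ on $D_\rho(0)$ that fixes $0$. It is univalent and omits all critical points. Since it omits $-1/4$ and $\infty$, there is a univalent function $\psi$ on $\HH$ with
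\[
J(\psi(\omega))=\varphi(-\rho e^{i\omega}),\qquad
\psi(\omega)=\omega+i\log\frac1\rho+\sum_{m\ge1}b_me^{im\omega}.
\]
Let $A_0$ be the area of the complement of $\varphi(D_\rho(0))$. Let $E=\pi\sum m|b_m|^2$, which is the integral of $|\psi'-1|^2$ over a period strip.

\begin{lem}[Area theorem]\label{areathm}
$A_0+E=2\pi\log(1/\rho)\le2\pi\eps$. In particular, $\rho\le1$.
\end{lem}

\begin{proof}
One period of the region between the curves $\pm\psi(\R+it)$ covers the complement of $\varphi(D_{\rho e^{-t}}(0))$ twice. By Green's formula, that complement has area
\[
\int\Imm\psi\;d\Ree\psi=2\pi\bigl(t+\log(1/\rho)\bigr)-\pi\sum m|b_m|^2e^{-2mt}.
\]
Let $t\to0$.
\end{proof}

Let $\HH_0=\{\Imm\omega>3\eps\}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{close}
|\psi(\omega)-\omega|\le\eps^{1/3}\ \text{ on }\overline{\HH_0},\qquad
\psi'(\omega)=1+O(\sqrt\eps)\ \text{ for }\Imm\omega\ge1/4 .
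\end{equation}
In particular, $\psi(\HH_0)$ contains the half-plane $y>\eps^{1/3}$.

Put $q=f\circ J$ and $U=\log|q'|$. By \eqref{J}, $U=\frac12\log|z^2(1+4z)f'(z)^2|$ is a subharmonic function of $z$. Differentiating $q(\psi(\omega))=-\rho e^{i\omega}$ gives
\begin{equation}\label{qprime}
q'(\psi(\omega))=-i\rho e^{i\omega}/\psi'(\omega).
\end{equation}
So $U\le1$ where $|y|>1/2$.

\begin{lem}\label{budget}
The set $Z=\{z:|y|\le1,\ |U|>\ell\}$ has area at most $(2\pi+o(1))\eps$.
\end{lem}

\begin{proof}
If $J(\psi(\omega))\in Z$, then $\Imm\omega\le2$, so $\bigl|\log|\psi'|\bigr|>\ell-3$ by \eqref{qprime}. At such a point $|\psi'|\le(1+o(1))|\psi'-1|$. Hence $\area Z\le A_0+(1+o(1))E$.
\end{proof}

So far we have used only one critical point. To use the others, let $\Omega$ be the component of $\{|f(z)/z|<K\}$ containing $0$. It is bounded and simply connected, and it contains no critical point. By \eqref{koebe} it contains $J(\psi(\HH_0))$, because $(1+e^{-3\eps})^2<K$.

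Since $\Omega$ omits $-1/4$, the set $J^{-1}(\Omega)$ is the disjoint union of two periodic domains $\pm\widetilde\Omega$, with $\psi(\HH_0)\subset\widetilde\Omega$. It follows that $y\ge-\eps^{1/3}$ on $\widetilde\Omega$. The function $q'(\zeta)e^{-i\zeta}$ on $\widetilde\Omega$ defines a zero-free holomorphic function on $\Omega$, with value $-i$ at $0$. So there is a branch
\[
h=\log q'\quad\text{on }\widetilde\Omega,\qquad h(\zeta)-i\zeta\to-i\pi/2\quad(y\to+\infty),
\]
and $\Ree h=U$. We set $s=1+\eta^2/100$ and
\[
G=\{\zeta\in\widetilde\Omega:\eta<x<2\pi-\eta,\ y<1,\ |q|<s\},\qquad
\Delta=\{z:\theta\le\eta,\ |y|\le1\}.
\]
The map $J$ is injective on $G$. The set $\Delta$ is a connected compact neighborhood of $-1/4$, disjoint from $J(G)$.

\begin{lem}\label{Gprops}\leavevmode
\begin{enumerate}
\item[(a)] $\overline G$ is a compact subset of $\widetilde\Omega$. At each point of $\partial G$ we have $\theta=\eta$, $y=1$, or $|q|=s$.
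\item[(b)] The set $G^*=\{\zeta\in G:|h|>\ell\}$ has area $O(\eps)$ and lies in $\{|y|\le1/2\}$.
\item[(c)] There is a constant $C$ such that $U\le Cd$ on $\Delta$ and $U\ge-Cd$ on $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $z$ be a critical point or a point of $\partial\Omega$. Then $|y|\le\eps^{1/3}$ and $|z|\le|f(z)|/K$. By \eqref{J},
\begin{equation}\label{tip}
|f(z)|\le1+\eta^2/50\quad\Longrightarrow\quad\theta(z)\le\eta/2 .
\end{equation}
So $\overline G$ does not meet $\partial\widetilde\Omega$.

(b) For real $v$, let $t(v)$ be the largest $t$ with $|\psi'(v+it)-1|\ge1/2$, or $0$ if there is none. The sub-mean value inequality on the disk of radius $t(v)/2$ about $v+it(v)$ gives
\[
t(v)\lesssim\iint_{|\Ree\omega-v|\le\Imm\omega}\frac{|\psi'-1|^2}{\Imm\omega}.
\]
Hence $\int_0^{2\pi}t(v)\,dv\lesssim E$. Suppose that $\omega=v+it$ with $t>t(v)+3\eps$. Continuing \eqref{qprime} down from $i\infty$, we get
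\[
h(\psi(\omega))=\log\rho+i\omega-i\pi/2-\log\psi'(\omega)
\]
with the principal logarithm. This is bounded when $\psi(\omega)\in G$. The rest of $G$ has area at most $A_0+2E+2\int_0^{2\pi}(t(v)+3\eps)\,dv=O(\eps)$. The last assertion follows from \eqref{close}.

(c) We have $f'(z)=\prod(1-z/c_i)$, with $|c_i|\ge\rho/4$ by \eqref{koebe}. This gives the bound on $\Delta$.

Now let $z\in J(G)$. Then $|z|\ge1/6$ and $|q'|\gtrsim|zf'(z)|$, so we may assume that $|zf'(z)|\le2^{-d}\eta^2/300$. Let $c$ be a critical point nearest to $z$. Then $|z-c|\le|z+1/4|\le3|z|$, and $|f'|\le2^d|f'(z)|$ on the segment $[z,c]$. Hence $|f(c)|\le1+\eta^2/50$. By \eqref{tip}, $\theta(c)\le\eta/2$, and so $|z-c|\gtrsim|z|$. Every factor $|1-z/c_i|$ is therefore bounded below by a positive constant.
\end{proof}

\section{The Area of the Valleys and Ridges}\label{lifts}

We apply Lemma~\ref{LA} to $h$ on $G$. Only finitely many critical values of $h$ come from $\overline G$, and all rays and circles below are chosen to avoid them. Call a lift \dfn{long} if its length exceeds $\eps^{1/4}$, and \dfn{short} otherwise. Put $L_0=\frac1{100}\log(1/\eps)$. By Lemmas~\ref{LA} and~\ref{Gprops}(b), we can make the following choices.
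\begin{itemize}
\item Choose $L\in[L_0,2L_0]$ with $\Sq(C_L)=O(\eps)$. Then $C_L$ has no long lift.
\item Let $\nu(\alpha)$ be the number of long lifts of $[\ell^2,3L]e^{i\alpha}$. Then
\begin{equation}\label{nu}
\int_0^{2\pi}\nu(\alpha)\,d\alpha=O(\ell\sqrt\eps)=o(1).
\end{equation}
Choose $\alpha_0\in(0,1)$ with $\nu(\alpha_0)=0$.
\item Let $R^*=2Cd/\sin\eta$, with $C$ as in Lemma~\ref{Gprops}(c). Choose $\beta_0\in(\pi-1,\pi+1)$ with
\begin{equation}\label{beta}
\Sq\bigl([L,R^*]e^{i\beta_0}\bigr)=O(\eps\log d).
\end{equation}
\end{itemize}

Let $W$ be the component of $\{\zeta\in G:|h|<L\}$ that contains the rectangle $\eta<x<2\pi-\eta$, $1/2<y<1$. Define the \dfn{layer}
\[
\LL=\{\zeta\in W:|h|>\ell^2,\ |q|\le1+\eps^{1/4},\ \theta>6\eta\},
\]
and count the solutions of $h=a$ in it with weights:
\[
\Sigma(a)=\sum_{\zeta\in\LL,\ h(\zeta)=a}(\theta(\zeta)-6\eta)^2 .
\]
The three sets
\[
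Z\cap J(\LL),\qquad J\{\zeta\in G:|h|\ge L,\ U<-\ell\},\qquad\{z:U>L\}
\]
are disjoint subsets of $Z$. Call their areas $A_1$, $A_-$ and $A_+$, and put $A_2=A_-+A_+$. By Lemma~\ref{budget},
\begin{equation}\label{sum}
A_1+A_2\le(2\pi+o(1))\eps .
\end{equation}

\begin{prop}\label{count}
For almost every $\alpha$ and all $R\in(\ell^2,L)$,
\[
\Sigma(Re^{i\alpha})\le\Sigma^*+\pi^2\nu(\alpha),\qquad\text{where}\quad
\Sigma^*=\frac{(A_2+o(\eps))\log d}{2\pi-2\eta}.
\]
\end{prop}

\begin{proof}
Discard the solutions that lie on long lifts of $[\ell^2,3L]e^{i\alpha}$. This lowers the sum by at most $\pi^2\nu(\alpha)$. Call the remaining solutions $\zeta_j$, and put $w_j=\theta(\zeta_j)-6\eta$.

\smallskip\noindent\emph{Step 1: moving to the circle.}
Along a short lift on which $|h|\le3L$, the function $q$ changes by at most $e^{3L}\eps^{1/4}=o(1)$, and $\theta$ changes by $o(1)$. By Lemma~\ref{Gprops}(a) and (b), a chain of boundedly many such lifts in $G^*$ which starts at $\zeta_j$ cannot reach $\partial G$.

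Starting at $\zeta_j$, we may therefore lift the following path. It runs radially to $Le^{i\alpha}$, then counterclockwise along the circle to $Le^{i\alpha_0}$, and then once more around the circle. Write the last part of the lift as $\zeta_j(\beta)$, where $h(\zeta_j(\beta))=Le^{i\beta}$ and $\alpha_0\le\beta<\alpha_0+2\pi$. This arc has $W$ on its inner side. On it $|q|\le1+o(1)$ and $\theta=\theta(\zeta_j)+o(1)$. By uniqueness of lifting, the points $\zeta_j(\beta)$ are distinct for each fixed $\beta$.

\smallskip\noindent\emph{Step 2: the valleys.}
Let $|\beta-\pi|\le\pi/2-\eta$, and lift the segment $[L,R^*]e^{i\beta}$ from $\zeta_j(\beta)$. By Lemma~\ref{Gprops}(c), the lift reaches $\partial G$. If it ends where $\theta=\eta$, its length is at least $w_j$. Otherwise it ends where $|q|=s$. Since $|q'|\le e^{-L|\cos\beta|}$ along it, its length is then $\gtrsim e^{L|\cos\beta|}$, which also exceeds $w_j$.

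On these segments $\Ree h\le-L\sin\eta<-\ell$. So Lemma~\ref{LA} gives
\begin{equation}\label{valleys}
(\pi-2\eta)\sum w_j^2\le A_-(\log d+O(1)).
\end{equation}
For $\beta=\beta_0$, \eqref{beta} shows that only $O(e^{-L}\eps\log d)=o(\eps\log d)$ of the lifts end where $|q|=s$. Call the other indices \emph{good}. For a good index $j$, let $P_j$ be the path that follows $\zeta_j(\beta)$ for $\alpha_0\le\beta\le\beta_0$ and then the radial lift. The path $J(P_j)$ ends in $\Delta$.

\smallskip\noindent\emph{Step 3: the ridges are distinct.}
Let $Q_j$ be the lift of $[L,3L]e^{i\alpha_0}$ from $\zeta_j(\alpha_0)$. It is short, and at its end $U=3L\cos\alpha_0>L+1$. We now work in the $z$-plane and identify $G$ with $J(G)$. Let $V_j$ be the component of $\{U>L\}\smallsetminus\Delta$ containing the end of $Q_j$.

Suppose that $V_i=V_j$ for two good indices $i\ne j$. There is then a simple arc in $Q_i\cup V_i\cup Q_j$ from $\zeta_i(\alpha_0)$ to $\zeta_j(\alpha_0)$. It begins along $Q_i$ and ends along $Q_j$, since $U<L$ at its endpoints. Close it up by a simple arc through $W$. The result is a Jordan curve disjoint from $\Delta$.

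This curve crosses the level set $|h|=L$ outward at $\zeta_i(\alpha_0)$ and inward at $\zeta_j(\alpha_0)$. The paths $P_i$ and $P_j$ both start in the direction of increasing $\arg h$, so they start on opposite sides of the curve. They never meet it again, because after their initial points they satisfy $|h|\ge L$, $\arg h\ne\alpha_0$ and $U\le L$. But both end in the connected set $\Delta$. This is a contradiction.

\smallskip\noindent\emph{Step 4: the area of the ridges.}
At most one of the distinct sets $V_j$ is unbounded. For any other, let $u=U-L$ on $V_j$ and $u=0$ elsewhere. This function is subharmonic outside $\Delta$. By the maximum principle and Lemma~\ref{Gprops}(c), it is $O(d)$. Lemma~\ref{carleman}, applied to $u\circ J$, gives $\area V_j\ge\pi w_j^2/(\log d+O(1))$. Summing, and allowing for the omitted indices, we get
\[
\pi\sum w_j^2\le A_+(\log d+O(1))+o(\eps\log d).
\]
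Adding this to \eqref{valleys} proves the proposition.
\end{proof}

\section{The Upper Bound}\label{upper}

Proposition~\ref{count} limits how often $h$ can take a value in the layer. We now show that $\log|h|$ must nevertheless increase by nearly $\ell$ across the layer, along almost all of its length.

\begin{lem}\label{climb}
$\displaystyle\iint_\LL(\theta-6\eta)\left|\frac{h'}h\right|\ge\bigl((\pi-6\eta)^2-o(1)\bigr)\,\ell$.
\end{lem}

\begin{proof}
We have $|q|<1$ on $\pm\psi(\HH)$, so the set $\{|q|\ge1\}$ has area at most $2A_0$ per period. For $x$ outside a set of measure $O(\sqrt\eps)$, it meets the vertical line at $x$ in length at most $\sqrt\eps$.

Take such an $x\in(6\eta,2\pi-6\eta)$, and descend along the line from $y=1$ until we first leave $W$. This must happen, since $y\ge-\eps^{1/3}$ on $G$. Along the way $|q'|\le e^L$, so $|q|\le1+e^L\sqrt\eps\le1+\eps^{1/4}$. By Lemma~\ref{Gprops}(a), the exit point has $|h|=L$. At the start, $|h|\le\ell$. So the integral of $|h'/h|$ over the part of the line in $\LL$ is at least $\log(L/\ell^2)$, which is $(1+o(1))\ell$ by \eqref{params}. Multiply by $\theta-6\eta$ and integrate in $x$.
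\end{proof}

\begin{thmA}
Let $0<k<\pi$. If $d$ is sufficiently large, then every polynomial $f$ of degree $d$ with $f(0)=0$ and $f'(0)\neq0$ satisfies $S(f)<4e^{-k\sigma_d}$.
\end{thmA}

\begin{proof}
Suppose that this fails for arbitrarily large $d$, and use the notation above. For a set $I$ of angles, a change of variables, Proposition~\ref{count} and \eqref{nu} give
\begin{equation}\label{energy}
\iint_{\LL\cap\{\arg h\in I\}}(\theta-6\eta)^2\left|\frac{h'}h\right|^2
=\int_I\int_{\ell^2}^L\Sigma(Re^{i\alpha})\frac{dR}R\,d\alpha
\le(1+o(1))\,\ell\,\bigl(|I|\Sigma^*+1\bigr).
\end{equation}
We split the integral in Lemma~\ref{climb} into two parts, and apply the Cauchy--Schwarz inequality and \eqref{energy} to each.

The part of $\LL$ where $|U|\le\ell$ has area $O(\eps)$. On it $|\cos\arg h|\le1/\ell$, so we can take $|I|=O(1/\ell)$. Since $\eps\Sigma^*=O(\ell)$ by \eqref{params}, this part contributes $O(\sqrt\ell)$.

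The rest of $\LL$ has area $A_1$. By \eqref{sum}, $A_1A_2\le(\pi^2+o(1))\eps^2$. The square of its contribution is therefore at most
\[
(1+o(1))\,\ell A_1(2\pi\Sigma^*+1)
\le\Bigl(\frac{\pi^3}{\pi-\eta}+o(1)\Bigr)\ell\,\eps^2\log d
=\Bigl(\frac{\pi^3k^2}{\pi-\eta}+o(1)\Bigr)\ell^2 .
\]
Comparison with Lemma~\ref{climb} gives $(\pi-6\eta)^4\le\pi^3k^2/(\pi-\eta)$. As $k<\pi$, this is false for small $\eta$.
\end{proof}

\section{How to Turn a Holomorphic Function into a Polynomial}\label{glue}

We turn to the lower bound, and drop the notation of Sections~\ref{branch}--\ref{upper}.

Let $X$ be a closed Jordan domain, and let $\Phi$ map its exterior conformally onto $\{|w|>1\}$, fixing $\infty$. Let $g=\log|\Phi|$ be the Green function, extended by $0$ on $X$. Our function on $X$ will have critical points of very high multiplicity, which an additive perturbation would scatter. We therefore perturb its derivative multiplicatively.

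\begin{prop}\label{gluing}
Fix $C_0$, and let $\tau>0$ be sufficiently small. Suppose that $D_\tau(0)\subset X\subset D_{1/\tau}(0)$. Let $F$ be holomorphic near $\{g\le5\tau\}$ with $F(0)=0$. Suppose that for some $M\in[1,1/\tau]$,
\[
M\le|F|\le C_0M\quad\text{and}\quad|F'|\ge\tau^2\qquad\text{on }\{0<g\le5\tau\}.
\]
Then for every integer $d$ with $\tau^{-1}\log^2\tau\le d\le\tau^{-2}$ there is a polynomial $f$ of degree $d$, with $f(0)=0$ and $f'(0)=F'(0)(1+O(\tau))$, each of whose critical points $c$ is of one of two kinds:
\begin{enumerate}
\item[(i)] $c\in X$, $F'(c)=0$ and $f(c)=F(c)+O(\tau)$;
\item[(ii)] $0<g(c)<5\tau$ and $|f(c)|\ge M/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a quantity \emph{moderate} if it is $\tau^{-O(1)}$, and \emph{negligible} if it is $O(\tau^m)$ for every $m$. The capacity of $X$ lies in $[\tau,1/\tau]$. By the distortion theorems, $|\Phi'|^{\pm1}$ is moderate on $\{\tau/2\le g\le5\tau\}$. So are the lengths of the level curves of $g$ there, and the reciprocal of the distance between two of them whose levels differ by $\tau/4$. By Cauchy's estimate, $F'$ is moderate on $\{g\le4\tau\}$.

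Put $Q=(e^{-2\tau}\Phi)^d$. Since $d\tau\ge\log^2\tau$, the ratio $Q'/F'$ is negligible where $|g-\tau|\le\tau/2$, and $F'/Q'$ is negligible where $|g-3\tau|\le\tau/2$. Let $\Gamma_m=\{g=m\tau\}$, positively oriented. Define $R=F'$ inside $\Gamma_1$, $R=F'+Q'$ between $\Gamma_1$ and $\Gamma_3$, and $R=Q'$ outside $\Gamma_3$. Set
\[
\chi(z)=\frac1{2\pi i}\int_{\Gamma_1}\log\Bigl(1+\frac{Q'}{F'}\Bigr)\frac{dv}{v-z}
-\frac1{2\pi i}\int_{\Gamma_3}\log\Bigl(1+\frac{F'}{Q'}\Bigr)\frac{dv}{v-z}.
\]
Moving the contours away from $z$ shows that $\chi$ is uniformly negligible. Its jumps across the two curves cancel those of $\log R$, so $Re^\chi$ is entire. By its growth, it is a polynomial of degree $d-1$. Let $f$ be its primitive with $f(0)=0$.

The critical points of $f$ are the zeros of $R$, so there are none on $\Gamma_1$ and none on or outside $\Gamma_3$. A point on or inside $\Gamma_1$ can be joined to $0$ within $\{g\le\tau\}$ by a path of moderate length, made of two segments and an arc of $\Gamma_1$. So $f-F$ is negligible there. This gives (i) for the critical points inside $\Gamma_1$.

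At a critical point $c$ between the curves, $Q'(c)=-F'(c)$. Cauchy's estimate in the coordinate $\log\Phi$ gives $|F'\Phi/\Phi'|\le C_0M/\tau$ at $c$. Hence
\[
|Q(c)|\le\frac{C_0M}{d\tau}\le\frac M4 .
\]
Along the external ray from $\Gamma_1$ to $c$, $|Q|$ increases, so $R$ is moderate on it. Integrating, we find that $f(c)-F(c)-Q(c)$ is negligible. This gives (ii).
\end{proof}

\section{The Model Function}\label{model}

We first fix the positions of the valleys. There are a finite Blaschke product $\beta$, with real coefficients and $\beta(0)=0$, and a number $b_0>0$, such that $a(\theta)=b_0/|\beta'(e^{i\theta})|$ satisfies
\[
|\theta|+\eta\le a(\theta)\le|\theta|+2\eta\qquad(|\theta|\le\pi).
\]
Indeed, on the circle $|\beta'|$ is the sum of the Poisson kernels at the zeros of $\beta$. Approximate $1/(|\theta|+3\eta/2)$ uniformly by a symmetric combination of Poisson kernels with positive rational coefficients. Then multiply by a large common denominator $b_0$, and add a zero at the origin. The mean $\bar a$ of $a$ is at most $\pi/2+2\eta$.

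The large parameter is now an integer $T$. Put
\[
\kappa=\frac1{\log T},\qquad\ell=\log\log\log T,\qquad\sigma=\sqrt{\ell\kappa}=\sigma_T,
\]
and let $n$ be an even integer nearest to $\ell/(b_0\sigma)$. We shall often use the relations
\[
\kappa n\asymp\sigma,\qquad\kappa\gtrsim n^{-2},\qquad1/n=o(\sigma),\qquad n=T^{o(1)},\qquad\log\log n=\ell+O(1).
\]
Let $B(\omega)=-\beta(e^{i\omega})^n$ and $D=B'/(iB)$. The function $D/n$ does not depend on $T$, and it is holomorphic and zero-free near $\R$. On $\R$,
\begin{equation}\label{D}
D=nb_0/a,\qquad\ell/D=\sigma a\,(1+O(1/n)).
\end{equation}
The \dfn{nodes} $\theta_j$ are the real solutions of $B=1$. They are symmetric about $0$ and about $\pi$, and neither of these points is a node. Consecutive nodes are $(2\pi+o(1))/D\asymp1/n$ apart. For real $\theta$, we always write $\theta_j$ for a nearest node, and put
\[
u=u(\theta)=|\theta-\theta_j+i/T| .
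\]

Let $\lambda=5\log n$, $r=e^{-\lambda/T}$, and
\[
b(w)=\frac{r-w}{1-rw},\qquad G(w)=\frac{e^\lambda\,b(w)^T}{(1-rw)^2},\qquad V(w)=\int_0^w\frac{G(v)-1}v\,dv .
\]
Then $G(0)=1$ and $G=-H'$, where
\[
H=\Lambda b^{T+1},\qquad\Lambda=\frac{e^\lambda}{(T+1)(1-r^2)}\sim\frac{n^5}{2\lambda}.
\]

\begin{lem}\label{V}
For $0\le w\le r$ we have $V(w)=-\log^+(\lambda w)+O(\min(1,\lambda w))$. For $|w|=1$ we have $|V(w)|\sim\Lambda$.
\end{lem}

\begin{proof}
For $|w|\le1/\lambda$ we have $G(w)=1+O(\lambda|w|)$. On $[0,r]$ the function $G$ is nonnegative, so $\int_{1/\lambda}^rG(v)\,dv/v\le\lambda H(0)=O(1)$. This proves the first claim.

For the second, put $H_2(w)=H(w)-H(0)+w$, which has a double zero at $0$. Integration by parts gives
\[
V(w)=-\frac{H_2(w)}w-\int_0^w\frac{H_2(v)}{v^2}\,dv .
\]
Since $1-|b(v)|^2\ge\frac12(1-r^2)(1-|v|)$, we have $|H(v)|\le\Lambda e^{-\lambda(1-|v|)/3}$. So the integral is $O(\Lambda/\lambda)$; for $|v|\le1/2$ we use the maximum principle here. Finally, $|H|=\Lambda$ on the circle.
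\end{proof}

Let $\tilde a$ be the holomorphic function of $e^{i\omega}$, defined near the closed unit disk, with $\Ree\tilde a=a$ on $\R$ and $\tilde a(i\infty)=\bar a$. The \dfn{model function} is
\[
P(\omega)=\int_{i\infty}^\omega P_0'(v)\,G(B(v))\,dv,\qquad\text{where}\quad P_0(\omega)=-e^{i\omega+\sigma\tilde a(\omega)}.
\]
It is a holomorphic function of $e^{i\omega}$, and $P(\omega)\sim-e^{\sigma\bar a}e^{i\omega}$ at $i\infty$. Its critical points in $\overline\HH$ are the solutions of $B=r$. There is one for each node, namely $\omega_j=\theta_j+O(\lambda/(nT))$.

\begin{lem}\label{P}\leavevmode
\begin{enumerate}
\item[(a)] $|P(\omega_j)|=1+O(1/n)$ for every $j$.
\item[(b)] If $\theta\in\R$ and $|\omega-\theta|\le u^2n^{-6}$, then $|P(\omega)|\asymp\Lambda/n$ and $|P'(\omega)|\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega$ be real or one of the $\omega_j$. We have $d(P-P_0)=(P_0'/iD)\,dV(B)$. Integrate this by parts along the curve ending at $\omega$ on which $\arg B$ is constant. Start where $|\beta|$ has a fixed value close to $1$; there $P-P_0$ and $V(B)$ are exponentially small in $n$. On the curve $(P_0'/D)'=O(1/n)$, and the element of length is $O(1/n)|dB/B|$. Hence
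\[
P(\omega)=P_0(\omega)+\frac{P_0'(\omega)}{iD(\omega)}V(B(\omega))
+O\Bigl(\frac1{n^2}\Bigr)\Bigl(1+\int_0^{B(\omega)}|V(w)|\frac{|dw|}{|w|}\Bigr).
\]
At $\omega_j$, Lemma~\ref{V} shows that the integral is $O(\ell^2)$ and that $V(r)=-\ell+O(1)$. So
\[
P(\omega_j)=P_0(\theta_j)\bigl(1-\ell/D(\theta_j)+O(1/n)\bigr).
\]
Since $|P_0(\theta_j)|=e^{\sigma a(\theta_j)}$, part (a) follows from \eqref{D}.

For real $\omega$ the integral is $O(\Lambda)$ by the Schwarz lemma, so $|P|\asymp\Lambda/n$ on $\R$. Next, $|1-rB(\theta)|\gtrsim n|\theta-\theta_j|+\lambda/T\ge u$. On the disk in (b), $B$ changes by $O(u^2n^{-5})$, and so $b(B)$ changes by $o(1/T)$. Thus $e^\lambda\lesssim|P'|\lesssim e^\lambda u^{-2}$ on this disk, and $P$ changes by $O(1/n)$.
\end{proof}

\section{The Comb}\label{comb}

We now construct a univalent map which carries every node close to $0$, and hence, after applying $J$, close to $-1/4$. Put $\delta=\sigma^{2/3}$. For the nodes in $(-\pi,\pi)$, let
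\[
\gamma_j=(1-\delta)\kappa\theta_j,\qquad\mu_j=\kappa\,a(\theta_j)\operatorname{sgn}\theta_j,\qquad
A=\eta\sigma+\sum_{\theta_j>0}(\gamma_j+\mu_j)\theta_j .
\]
Since $|\gamma_j|\le|\mu_j|$ and the nodes have density $D/2\pi$, \eqref{D} gives
\begin{equation}\label{A}
A\le\eta\sigma+(2+o(1))\,\kappa\int_0^\pi\frac{\theta\,aD}{2\pi}\,d\theta=\Bigl(\frac\pi2+\eta+o(1)\Bigr)\sigma .
\end{equation}
Define
\[
\psi(\omega)=\omega+iA+\sum_j\Bigl[\gamma_j\log\bigl(1-e^{i(\omega-\theta_j)-1/T}\bigr)+\mu_j\log\bigl(1-e^{i(\omega-\theta_j)-\kappa}\bigr)\Bigr].
\]
Then $\psi(\omega+2\pi)=\psi(\omega)+2\pi$ and $\psi(-\bar\omega)=-\overline{\psi(\omega)}$.

The curve $\psi([0,\pi])$ can be pictured as a staircase which descends from left to right. At the $j$th step, a horizontal tooth of width about $\pi\gamma_j$ runs to the left, almost to the imaginary axis. The terms with $\mu_j$ leave gaps of width about $\pi\mu_j$ between the teeth. Let $\theta_1<\dots<\theta_m$ be the nodes in $(0,\pi)$.

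\begin{lem}\label{psi}
Let $0\le\theta\le\pi$.
\begin{enumerate}
\item[(a)] $|\psi'(\theta)|\asymp1+|\gamma_j|/u$, and $\psi'(\theta)=1+o(1)$ if $u\gtrsim1/n$. Within distance $\frac12\min(u,\kappa)$ of $\theta$ we have $|\psi''|\lesssim|\gamma_j|/u^2+1/\kappa$.
\item[(b)] $\Imm\psi'<0$ on $(0,\pi)$, and $\eta\sigma\le\Imm\psi\lesssim\sigma$ there. On $[\theta_p-2\kappa,\theta_p-\kappa]$, $\Imm\psi$ drops by $\gtrsim\kappa$. For $p<m$, on $[\theta_p+\kappa^2,\theta_{p+1}-\kappa^2]$ it drops by at least $(\pi-o(1))\kappa\,a(\theta_p)$.
\item[(c)] $\delta\theta/2\le\Ree\psi(\theta)\le\theta$. If $\theta\ge\theta_1/4$, then
\begin{equation}\label{Re}
\Ree\psi(\theta)=\theta-\gamma_j\log(1/u)+O(\theta\sigma\log n).
\end{equation}
\item[(d)] $\psi$ is univalent on $\overline\HH$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry, we can take the nearest node $\theta_j$ in $(0,\pi)$.

(a) The other nodes contribute $O(\kappa n\log n)=o(1)$ to $\psi'$, and $O(\kappa n^2)=o(1/\kappa)$ to $\psi''$. Thus
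\[
\psi'(\theta)=1+\frac{\gamma_j}{\theta-\theta_j+i/T}+\frac{\mu_j}{\theta-\theta_j+i\kappa}+o(1).
\]
Only the lower bound for $|\psi'|$ needs comment. If $|\theta-\theta_j|$ exceeds a large multiple of $\kappa$, then $|\psi'|\ge1/2$. Otherwise $-\Imm\psi'\gtrsim1$, because $\mu_j\asymp\kappa$. In both cases $|\psi'|\ge\gamma_j/u-O(1)$ as well.

(b) Group the terms of $\psi$ in symmetric pairs
\[
c\log\bigl(1-te^{i(\theta-\theta_p)}\bigr)-c\log\bigl(1-te^{i(\theta+\theta_p)}\bigr),\qquad c>0,\quad0<t<1 .
\]
Let $\mathcal P_t(v)=(1-t^2)/|1-te^{iv}|^2$. A pair contributes $-\frac c2[\mathcal P_t(\theta-\theta_p)-\mathcal P_t(\theta+\theta_p)]$ to $\Imm\psi'$, and this is negative on $(0,\pi)$. For $t=e^{-\kappa}$ the contribution is
\[
-\mu_p\Bigl[\frac{\kappa}{(\theta-\theta_p)^2+\kappa^2}+O(\kappa n^2)\Bigr].
\]
Integrating this for the adjacent nodes gives the two drops. The total drop on $[0,\pi]$ is $O(\kappa n)=O(\sigma)$. At $\theta=\pi$, a pair has imaginary part $2c\arg(1+te^{-i\theta_p})\in[-c\theta_p,0]$. So $\eta\sigma\le\Imm\psi(\pi)\le A$.

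(c) The real part of a pair is at most $0$, and it is $O(c\theta/|\theta-\theta_p|)$. So $\Ree\psi\le\theta$, and the pairs with $p\ne j$ contribute $O(\theta\sigma\log n)$ in total. If $\theta\le\theta_1/4$, this estimate covers $p=j$ too, and $\Ree\psi\sim\theta$. Otherwise the pairs with $p=j$ contribute $-\gamma_j\log(1/u)+O(\kappa\log n)$, and $\kappa\lesssim\theta\sigma$. This proves \eqref{Re}.

If $u\ge n^{-3}$, then \eqref{Re} gives $\Ree\psi\sim\theta$. If not, then $\theta_j=\theta(1+O(n^{-2}))$. Since $\gamma_j\log(1/u)\le(1-\delta)\theta_j$ and $\sigma\log n=o(\delta)$, we get $\Ree\psi\ge\delta\theta/2$.

(d) By (b), (c) and symmetry, $\psi$ is injective on $\R$. So $e^{i\psi}$, as a holomorphic function of $e^{i\omega}$, is injective on the unit circle. It is therefore injective on the closed disk.
\end{proof}

Since $\Imm\psi\ge\eta\sigma$, the set $X=J(\psi(\overline\HH))\cup\{0\}$ is a closed Jordan domain. By \eqref{koebe} and \eqref{J},
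\begin{equation}\label{Xsize}
D_{1/5}(0)\subset X\subset\{|z|\le(\eta\sigma)^{-2}\}.
\end{equation}
The exterior of $X$ lifts to the region $\EE$ between the curves $\pm\psi(\R)$. We regard its Green function $g$ as a positive superharmonic function on $\EE$. By Lemma~\ref{psi}(b),
\begin{equation}\label{left}
x+iy\in\EE,\quad0\le x\le\pi\quad\Longrightarrow\quad[-x,x]+iy\subset\EE .
\end{equation}
The degree of our polynomial depends on how small $g$ is near $\psi(\R)$. We estimate this in two steps.

\begin{lem}\label{disk}
There is a constant $c_0>0$ with the following property. For $0\le\theta\le\pi$, let $D_\theta$ be the open disk of radius $\varrho=c_0\gamma_j$ which is tangent to $\psi(\R)$ at $\psi(\theta)$ on the side of $\EE$. Then $D_\theta\subset\EE$.
\end{lem}

\begin{proof}
By Lemma~\ref{psi}(a), the curvature at $\psi(\theta)$ is $O(1/\gamma_j)$. Call $\theta$ \emph{terminal} if $\theta\le\theta_1/4$ or $\pi-\theta\le(\pi-\theta_m)/4$.

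The arc $\psi([-\theta_1/2,\theta_1/2])$ is a nearly horizontal graph. Parameters in $[\theta_1/2,\theta_1-\kappa]$ have $\Ree\psi\ge\theta_1/3$, and later parameters give points lower than the graph by $\gtrsim\kappa$. So over $|x|<\theta_1/3$, a band of thickness $\gtrsim\kappa$ below the graph lies in $\EE$. Near $\pi$ the curve is again a nearly horizontal graph. Since $\Ree\psi(\theta)\le\theta$, everything between it and the real axis lies in $\EE$. This settles the terminal parameters.

For any other $\theta$, the disk lies in $\{0<x<\pi,\ y>0\}$. If $c_0$ is small, Lemma~\ref{psi}(b) shows that it can meet the curve only at parameters in $(0,\pi)$ separated from $\theta$ by at most one node. On that arc the curvature is at most $1/\varrho$, and the tangent directions lie in a half circle.

We finish with the argument of Blaschke's rolling theorem. Follow the arc from $\psi(\theta)$ in either direction, with arclength parametrization $\zeta(s)$ and direction angle $\phi(s)$. After a reflection, we may assume that the center $O$ of the disk is on the left. Let $\phi^*$ be the maximum of $\phi$ on $[0,s]$. The component of $\zeta(s)-O$ in the direction $\phi^*-\pi/2$ is
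\[
\varrho\cos(\phi^*-\phi(0))+\int_0^s\sin(\phi^*-\phi).
\]
The integrand is nonnegative and $|\phi'|\le1/\varrho$. So the integral is at least $\varrho-\varrho\cos(\phi^*-\phi(0))$, and $|\zeta(s)-O|\ge\varrho$.
\end{proof}

For a disk $D'\subset\EE$ with center $O$ and radius $R$, let $\underline g(D')$ be the minimum of $g$ on the concentric closed disk of radius $R/2$. The minimum principle gives
\begin{equation}\label{harnack}
g(\zeta)\ge\underline g(D')\,\log_2\frac R{|\zeta-O|}\qquad(R/2\le|\zeta-O|<R).
\end{equation}

\begin{lem}\label{green}
Uniformly for $0\le\theta\le\pi$, we have $\underline g(D_\theta)\ge T^{-1-o(1)}/u$.
\end{lem}

\begin{proof}
By the same comparison, $\underline g$ changes by at most a bounded factor when a disk is moved within $\EE$ by a quarter of its radius, or is doubled or halved. So it changes by a factor $T^{o(1)}$ when a disk of radius $R$ travels a distance $o(R/\kappa)$. The same holds when a disk grows by a factor $n^{O(1)}$ while moving away from the side of a rectangle or band in $\EE$, since this takes $O(\log n)$ steps. We call such moves \emph{free}.

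The strip $|y|<\eta\sigma$ lies in $\EE$, and $\underline g(D_{\eta\sigma}(\pi))\ge1$ by \eqref{Xsize}. Moving this disk to $0$ is free. By Lemma~\ref{psi}(c), $\EE$ contains the column
\[
\{|x|<\kappa,\quad0\le y<\Imm\psi(\theta_1/2)\},
\]
whose height is $O(\sigma)$. So every disk of radius $\asymp\kappa$ in the strip or the column has $\underline g\ge T^{-o(1)}$.

For terminal $\theta$, the description in the last proof lets us reach such a disk from $D_\theta$ by free moves. The same is true for the remaining $\theta\ge\theta_m$. In that case $\varrho\asymp\kappa$, and by \eqref{Re} and \eqref{left} we may move the disk left by $o(1)$ and then down to the real axis. Since $u\ge1/T$, the lemma holds in these cases.

In all other cases $\theta\in[\theta_p,\theta_{p+1}]$ with $0\le p<m$, where for this proof we put $\theta_0=\theta_1/4$. To an interval $I\subset[\theta_p,\theta_{p+1}]$ containing $\theta$, associate the rectangle
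\[
\mathcal R(I)=\bigl\{|x|<\min_I\Ree\psi-2\varrho,\quad y\in\Imm\psi(I)\cup\Imm D_\theta\bigr\}.
\]
It lies in $\EE$ by \eqref{left}. Its width is $\gtrsim\delta/n$, which is much larger than $\kappa$.

Let $I_1$ be the smallest interval containing $\theta$ and $[\theta_{p+1}-2\kappa,\theta_{p+1}-\kappa]$. Each $\theta'\in I_1$ has $\theta'\ge\theta-2\kappa$. Moreover, either $u(\theta')\ge\kappa$, or $\theta'$ has the same nearest node as $\theta$ and $u(\theta')\ge u(\theta)$. So \eqref{Re} gives $\Ree\psi\ge\Ree\psi(\theta)-o(\theta_j)$ on $I_1$. As $\varrho\asymp\kappa\theta_j$, moving $D_\theta$ left into $\mathcal R(I_1)$ is free. This rectangle has height $\gtrsim\kappa$, so we may then enlarge the disk to radius $\asymp\kappa$. If $p=0$, a further free move takes it to the column.

If $p\ge1$, let $I_2\supset I_1$ be the smallest interval containing $\theta$ and $[\theta_p+\kappa^2,\theta_{p+1}-\kappa^2]$. In the same way, $\Ree\psi\ge\Ree\psi(\theta)-o(1)$ on $I_2$. So free moves bring the disk to the horizontal midline of $\mathcal R(I_2)$. By Lemma~\ref{psi}(b), the height $Y$ of this rectangle is at least $(\pi-o(1))\kappa\,a(\theta)$.

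On the middle third of the vertical axis of the rectangle, $g\ge T^{-o(1)}$. Consider a point of the midline with abscissa $x\ge0$, at distance at least $Y$ from the end. By separation of variables, the harmonic measure of that third, seen from this point in the right half of the rectangle, is $\gtrsim e^{-\pi x/Y}$. Hence
\[
\underline g(D_\theta)\ge T^{-o(1)}\exp\bigl(-\pi\Ree\psi(\theta)/Y\bigr).
\]
Write $u=T^{-t}$, with $0\le t\le1$. By \eqref{Re}, $\Ree\psi(\theta)=(1-t)\theta+o(1)$. Since $a(\theta)\ge\theta+\eta$, the right side is at least $T^{t-1-o(1)}$.
\end{proof}

\section{The Lower Bound}\label{lower}

\begin{thmB}
Let $k>\pi$. For every sufficiently large $d$ there is a polynomial $f$ of degree $d$ with $S(f)>4e^{-k\sigma_d}$.
\end{thmB}

\begin{proof}
Take $T=\lfloor d^{1/(1+2\eta)}\rfloor$ and $\tau=T^{-1-\eta}$. Then $\tau^{-1}\log^2\tau\le d\le\tau^{-2}$. Define $F$ on $X$ by
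\[
F(J(\psi(\omega)))=P(\omega),\qquad F(0)=0 .
\]
Comparing the two sides at $i\infty$ and using \eqref{A}, we get
\begin{equation}\label{F0}
F'(0)=e^{A+\sigma\bar a}\le e^{(\pi+3\eta+o(1))\sigma}.
\end{equation}
The critical points of $F$ in $X$ are $c_j=J(\psi(\omega_j))$, for the nodes in $(-\pi,\pi)$. By \eqref{Re} and Lemma~\ref{psi}(a), $\Ree\psi(\omega_j)=O(\delta)$. So \eqref{J} gives $|c_j|\le\frac14+O(\delta^2)$. Since $\delta^2=o(\sigma)$, Lemma~\ref{P}(a) shows that
\begin{equation}\label{crit}
|F(c_j)|=1+o(\sigma),\qquad|c_j|\le\tfrac14+o(\sigma).
\end{equation}

Next we extend $F$ beyond $X$. At each point $\psi(\theta)$, erect the normal segment of length $un^{-10}$ into $\EE$. It is much shorter than the radius of $D_\theta$, because $|\gamma_j|\gtrsim n^{-3}$. By Lemma~\ref{disk} and symmetry, $\psi(\theta)$ is the unique nearest point of the curve to each point of the segment. So the segments are disjoint, and they fill a collar along $\psi(\R)$.

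By Lemma~\ref{psi}(a), the local inverse of $\psi$ at $\theta$ is defined near the whole segment. It maps the segment into the disk
\[
|\omega-\theta|\le\frac{2un^{-10}}{|\psi'(\theta)|}\le u^2n^{-6}.
\]
These local inverses extend $\psi^{-1}$ holomorphically to the collar. The collar lies in $\{y\ge\eta\sigma/2\}$, where $J$ is injective modulo $2\pi$. So $F$ extends to its image. There $|z|=O(n^2)$ and $|(J\circ\psi)'|\le T^{1+o(1)}$, and Lemma~\ref{P}(b) gives
\[
|F|\asymp\Lambda/n,\qquad|F'|\ge T^{-1-o(1)}\ge\tau^2 .
\]
At the outer end of each segment, \eqref{harnack} and Lemma~\ref{green} give
\[
g\gtrsim un^{-10}\cdot T^{-1-o(1)}/u=T^{-1-o(1)},
\]
which exceeds $5\tau$. By the minimum principle, $\{0<g\le5\tau\}$ lies in the image of the collar.

Proposition~\ref{gluing} now applies with $M\asymp\Lambda/n$, and yields a polynomial $f$ of degree $d$. Its critical points of the second kind have $|f(c)/c|\gtrsim\Lambda/n^3\to\infty$. Those of the first kind are controlled by \eqref{crit}. With \eqref{F0}, we conclude that
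\[
S(f)\ge4\exp\bigl(-(\pi+3\eta+o(1))\,\sigma\bigr).
\]
Finally, $\sigma\le(1+\eta+o(1))\sigma_d$. It suffices to choose $\eta$ with $(\pi+3\eta)(1+\eta)<k$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Theorems~1 and~2 give $K_d=4\exp\bigl(-(\pi+o(1))\sigma_d\bigr)$, and $\sigma_d\to0$.
\end{proof}

\section{Concluding Remarks and Extensions}\label{remarks}

\begin{rem}
In the proof of Theorem~1, the size of the degree enters only through the two bounds of Lemma~\ref{Gprops}(c). The critical points are never counted. The examples show why counting them is inefficient. Only $O\bigl(\sqrt{\log d\,\log\log\log d}\,\bigr)$ distinct critical points have $|f(c)/c|$ of bounded size, and each of these has multiplicity $T$.
\end{rem}

\begin{rem}
We have not estimated the term $o(1)$ in Theorem~3, and the arguments need very large $d$. They give no information about the first degree in which $K_d>1-1/d$.
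\end{rem}

\begin{question}
For odd polynomials, Ng \cite{Ng} proved that $S(f)\le2$. Does the best constant in that class approach $2$ at the rate $\sigma_d$, and if so, with what coefficient?
\end{question}

\end{document}
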